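\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Designs on $S^2$ exceed the hexagonal bound]
{Spherical designs on $S^2$ exceed the hexagonal linear programming bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

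\begin{abstract}
We study the least number $N(t)$ of points in a spherical $t$--design on $S^2$.
The best known lower bound is $\liminf N(t)/t^2>0.275$, and the planar linear
program cannot give more than $\sqrt3/(2\pi)=0.27566\ldots$, the constant of
the hexagonal lattice. We show that this constant is not the true one: there is
$\eta>0$ such that $N(t)\geq(\sqrt3/(2\pi)+\eta)t^2$ for all large $t$.
The same gain holds on every closed Riemannian surface with nonzero Euler
characteristic, where it takes the form of an upper bound on the smallest weight
of a positive cubature formula. A flat torus attains the hexagonal constant, so
the topological assumption is needed. In the proof we magnify a design to a
planar measure with a spectral gap and show that, at the critical density, such a
measure has a single six-fold orientation on every large disc. The number $\eta$
is not explicit.
\end{abstract}

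\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian surface of area $|M|$. For $t>0$ let
$\Pi_t(M)$ be the span of the eigenfunctions of $-\Delta$ with eigenvalue at most
$t^2$. Points $p_1,\ldots,p_N\in M$ and weights $c_1,\ldots,c_N>0$ form a
\textbf{positive cubature formula of bandwidth $t$} if
\begin{equation}\label{cubature}
  \sum_{i=1}^N c_i f(p_i)=\int_M f\qquad\text{for every }f\in\Pi_t(M).
\end{equation}
If all weights equal $|M|/N$, the points form a \textbf{$t$--design}. They need
not be distinct. A \textbf{spherical $t$--design} on the unit sphere $S^2$ is a
list of points which averages exactly all polynomials of degree at most $t$. It
is in particular a $t$--design in the above sense. We write $N(t)$ for its least
possible size.

The order of $N(t)$ is $t^2$ by the theorem of Bondarenko, Radchenko and
Viazovska \cite{BRV13}, but the constant is unknown. Hardin and Sloane
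\cite{HS96} conjectured that $(\frac12+o(1))t^2$ points suffice. Recently Xu and
Xu \cite{XX26} proved $\limsup N(t)/t^2\leq 0.7352$ and announced a refinement to
$0.6165$. In the other direction, Delsarte, Goethals and Seidel \cite{DGS77}
showed $\liminf N(t)/t^2\geq\frac14$. Yudin \cite{Yud97} raised this to
$0.27244\ldots$ by linear programming, and Gorbachev to $0.275$, which is the
current record (see \cite[Section 1.2]{XX26}).

When a design is magnified by the factor $t$, the linear program for $N(t)$ turns
into the Cohn--Elkies program for circle packings \cite{CE03}, with the two
Fourier variables interchanged. That program was recently shown to be sharp
\cite{OAI26}. It follows routinely that $\liminf N(t)/t^2\geq\sqrt3/(2\pi)$.
The planar program gives no more, because the hexagonal lattice is feasible for it.

This paper answers the question whether $\sqrt3/(2\pi)$ is the true value of
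$\liminf N(t)/t^2$. The sphere cannot be covered by a single hexagonal crystal,
but this alone decides nothing. A few grain boundaries involve only $O(t)$ points,
and an inequality averaged over the sphere does not detect them. One has to show
that the design equations forbid such defects.

Our first main result does this in the plane. A planar measure with a spectral gap
and the critical size of atoms has, on every large disc, essentially one
orientation modulo $\pi/3$. No periodicity or stationarity is assumed. Our second
main result is that there is an absolute constant $\rho_1>\sqrt3/(8\pi^2)$ with the
following property. If $M$ has nonzero Euler characteristic and $t$ is large, then
every positive cubature formula of bandwidth $t$ on $M$ has a weight smaller than
$1/(\rho_1t^2)$. In particular,
\[
  \liminf_{t\to\infty}\frac{N(t)}{t^2}>\frac{\sqrt3}{2\pi}.
\]
The gain comes from a compactness argument and we have no numerical value for it.
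We do not determine the true constant, and the conjecture of Hardin and Sloane
remains open.

Several ideas in the proof are borrowed. Point sets with a spectral gap are called
\textit{stealthy} in physics \cite{TZS15,GL18}, and the orientation is measured by
a Fourier version of the bond-orientational order parameter \cite{NH79}. We
multiply weak limits as in the compensated compactness theory of Tartar and
G\'erard \cite{Tar90,Ger91}. The last step rests on the principle that an
integer-valued $H^{1/2}$ function is constant (see \cite{Bre02}).

\subsection{Reader's guide}
Section \ref{prelim} collects notation and the analytic tools.
Section \ref{plane} contains the planar result (Theorem \ref{single}) and its
extension to nearly critical measures (Corollary \ref{nonvanishing}).
In Section \ref{surfaces} we deduce the bound on closed surfaces
(Theorem \ref{main}) and on $N(t)$ (Corollary \ref{sphere}).

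\section{Preliminaries}\label{prelim}

The letter $C$ denotes positive constants which may change from line to line.

\subsection{Fourier transform}
We put $\widehat f(\xi)=\int_{\RR^2}f(x)e^{-ix\cdot\xi}dx$ and call
$\supp\widehat f$ the \textbf{spectrum} of $f$. The Fourier multiplier with symbol
$a$ is denoted by $a(D)$, and the open unit disc by $\DD$. Radial functions are
identified with their profiles, and unit vectors with angles. For a function
$\beta$ we write $\beta_R(x)=\beta(x/R)$.

Fix a radial Schwartz function $k_0\geq0$ with spectrum in $\DD$ such that
$k_0\geq1$ on $\overline\DD$. A multiple of $b^2$ will do, where
$\widehat b\geq0$ is a radial bump function supported in $\frac13\DD$. Let $\chi$
be the positive multiple of $k_0*k_0$ with $\int\chi^2=1$. Then $\chi$ is a radial
Schwartz function with spectrum in $\DD$. It is positive everywhere, because the
analytic function $k_0$ is positive almost everywhere.

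\subsection{Measures with a spectral gap}
A measure $\mu$ on $\RR^2$ is \textbf{translation bounded} if
$\sup_x\mu(x+\DD)<\infty$. For $\rho>0$ let $\cM(\rho)$ be the set of translation
bounded measures $\mu=\sum_iw_i\delta_{x_i}$, with distinct $x_i$ and all
$w_i\geq1/\rho$, such that
\begin{equation}\label{gap}
  \int f\,d\mu=\int f\,dx\qquad
  \text{for every Schwartz function $f$ with spectrum in $\DD$.}
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item There is an absolute constant $C$ such that $\mu(x+\DD)\leq C$ for all
  $\rho$, all $\mu\in\cM(\rho)$ and all $x$.
\item If $\mu\in\cM(\rho)$ and $f\in L^2$ has spectrum in $2\DD$, then
  $\int|f|^2d\mu\leq C\int|f|^2dx$.
\item If $\mu_n\in\cM(\rho_n)$ and $\rho_n\to\rho>0$, then a subsequence
  converges vaguely to an element of $\cM(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) apply \eqref{gap} to translates of $k_0$. For (2) write $f=f*k$ with a
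fixed Schwartz function $k$, so that $|f|^2\leq C|f|^2*|k|$, and use (1). By (1) a
subsequence in (3) converges vaguely, and also on Schwartz functions. Each disc
contains a bounded number of atoms of $\mu_n$. Hence the limit is atomic, with
atoms of mass at least $1/\rho$.
\end{proof}

\subsection{The Cohn--Elkies function}
Let $\Lambda$ be the hexagonal lattice with minimal distance $1$ and let
$L=\{x\colon x\cdot\lambda\in2\pi\ZZ\text{ for all }\lambda\in\Lambda\}$. The
number of points of $L$ per unit area is
\[
  \rho_0:=\frac{\sqrt3}{8\pi^2}.
\]
The following is the sharpness of the Cohn--Elkies bound in the plane. Its proof
uses interval arithmetic.

\begin{theorem}[\cite{OAI26}]\label{CE}
There is a real radial Schwartz function $F$ on $\RR^2$ with nonnegative Fourier
transform such that $F(\xi)\leq0$ for $|\xi|\geq1$, $F(0)=1$ and
$\int F=\sqrt3/2$.
\end{theorem}

Define $\varphi$ by $\widehat\varphi=F$. Then $\varphi\geq0$ and
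$\varphi(0)=\rho_0$.

\begin{lemma}\label{slope}
We have $F(1)=0$ and $F'(1)=-\frac13$.
\end{lemma}

\begin{proof}
Poisson summation gives
$\sum_{x\in L}\varphi(x/s)=\rho_0s^2\sum_{\lambda\in\Lambda}F(s\lambda)$ for $s>0$.
At $s=1$ the left side is at least $\rho_0$ and the right side is at most $\rho_0$.
So $\varphi$ vanishes on $L\setminus\{0\}$ and $F$ on $\Lambda\setminus\{0\}$. By
the sign conditions these zeros are critical points, except for the six vectors of
$\Lambda$ of length $1$. Differentiating at $s=1$ gives $0=2+6F'(1)$.
\end{proof}

\subsection{Semiclassical measures}
Let $(g_n)$ be bounded in $L^2(\RR^2)$, let $h=h_n\to0$ and write
$\Op(b)=b(y,hD)$. Along a subsequence there is a finite positive measure $m$ on
$\RR^2\times\RR^2$, the \textbf{semiclassical measure} of $(g_n)$, such that
$\langle\Op(b)g_n,g_n\rangle\to\int b\,dm$ for all $b\in C_c^\infty$. By the
symbolic calculus, $\|\Op(b)g_n\|_2^2\to\int|b|^2dm$ and
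$\|\Op(b)\|\leq\sup|b|+o(1)$. See \cite[Chapters 4 and 5]{Zwo12}.

\begin{lemma}\label{transport}
Assume that $g_n$ has spectrum in $\{\frac12\leq h|\zeta|\leq\frac32\}$. Put
\[
  g_n^s=e^{-is(|hD|-1)/h}g_n,\qquad
  d(s)=\limsup_n\|g_n^s-g_n\|_2^2,\qquad
  \Phi_s(y,\xi)=\Big(y+s\frac{\xi}{|\xi|},\xi\Big).
\]
If $E$ is a Borel set with $m(E)=0$, then $m(\Phi_s^{-1}E)\leq d(s)$.
\end{lemma}

\begin{proof}
By Egorov's theorem \cite[Theorem 11.1]{Zwo12}, the semiclassical measure of
$(g_n^s)$ is $m^s=(\Phi_s)_*m$. For $b\in C_c^\infty$ with $0\leq b\leq1$, the
triangle inequality for $\Op(b)g_n^s$ gives
\[
  \Big(\int b^2dm^s\Big)^{1/2}\leq\Big(\int b^2dm\Big)^{1/2}+d(s)^{1/2}.
\]
Now let $b\to\one_E$ in $L^2(m+m^s)$.
\end{proof}

\subsection{Products of weak limits}

\begin{lemma}\label{product}
Let $\Gamma,\Gamma'\subset\RR^2$ be closed cones with $\Gamma\cap\Gamma'=\{0\}$.
Let $I_n,I_n'$ be real functions, bounded in absolute value by $C(1+|y|)^{-6}$,
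which converge weakly to $I,I'$. Assume that for all $K\geq1$ and all $n$ the
function $I_n$ is at $L^1$--distance at most $CK^{-1/2}$ from a function in
$L^1\cap L^2$ with spectrum in $\Gamma+2K\overline\DD$. Assume the same for $I_n'$
and $\Gamma'$. Then $\int I_nI_n'\to\int II'$.
\end{lemma}

\begin{proof}
Let $q$ be real, homogeneous of degree $0$ and smooth away from $0$, with $q=0$
near $\Gamma\setminus\{0\}$ and $q=1$ near $\Gamma'\setminus\{0\}$. Let
$p\in C_c^\infty$ be real and equal to $1$ on $\DD$, and put
$p_K(\zeta)=p(\zeta/C_1K)$. If $C_1$ is large, then $q(1-p_K)$ vanishes on
$\Gamma+2K\overline\DD$ and $(1-q)(1-p_K)$ vanishes on $\Gamma'+2K\overline\DD$.
Call these two multipliers $Q$ and $Q'$. By the Mikhlin--H\"ormander theorem
\cite[Theorem 6.2.7]{Gra14} they are of weak type $(1,1)$ and bounded on $L^4$,
uniformly in $K$. Since $Q$ kills the function approximating $I_n$,
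\[
  \|QI_n\|_2\leq C\|QI_n\|_{1,\infty}^{1/3}\|QI_n\|_4^{2/3}\leq CK^{-1/6},
\]
and the same holds for $Q'I_n'$. Therefore
\[
  \int I_nI_n'
  =\langle p_K(D)I_n,I_n'\rangle+\langle QI_n,I_n'\rangle+\langle I_n,Q'I_n'\rangle
  =\langle p_K(D)I_n,I_n'\rangle+O(K^{-1/6}).
\]
For fixed $K$ we have $p_K(D)I_n\to p_K(D)I$ in $L^2$ by dominated convergence.
Let $n\to\infty$ and then $K\to\infty$.
\end{proof}

\subsection{Spectral kernels on surfaces}
Let $u_j$ be a real orthonormal basis of eigenfunctions of $-\Delta$ on $M$, with
eigenvalues $E_j$. Let $k$ be a real radial Schwartz function with spectrum in
$\DD$, and put
\[
  K_t(p,q)=\sum_j\widehat k\big(\sqrt{E_j}/t\big)u_j(p)u_j(q).
\]
Then $K_t(p,\cdot)\in\Pi_t(M)$ and $\int_MK_t(p,\cdot)=\widehat k(0)$. The
corresponding operator is a semiclassical pseudodifferential operator of order
$-\infty$ with parameter $1/t$ and principal symbol $\widehat k(|\xi|)$
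\cite[Theorem 14.9]{Zwo12}. Writing out its kernel in local coordinates gives
\begin{equation}\label{kernel}
  \big|K_t(p,q)-t^2k(t\dist(p,q))\big|\leq Ct\,(1+t\dist(p,q))^{-3}
\end{equation}
for $t\geq1$, where $C$ depends on $M$ and $k$.

\section{Planar measures of critical density}\label{plane}

In this section we attach to a planar measure a complex number which records its
orientation modulo $\pi/3$ on a disc of radius about $R$. We show that for large
$R$ this number has the same modulus, up to a small relative error, for all
measures in $\cM(\rho_0)$ (Theorem \ref{single}). Hence it does not vanish on a
slightly larger class (Corollary \ref{nonvanishing}).

By Lemma \ref{slope} we can fix $\delta\in(0,\frac12)$ such that
\begin{equation}\label{delta}
  F(r)\leq-\tfrac14(r-1)\qquad\text{for }1\leq r\leq1+\delta.
\end{equation}
Let $\cA=\{\xi\colon||\xi|-1|<\delta\}$. Fix a radial $\psi\in C_c^\infty(\cA)$
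with $0\leq\psi\leq1$ and $\psi=1$ near the unit circle. For a translation bounded
measure $\mu$ and $R\geq2$ put
\[
  \nu=\chi_R\,\mu,\qquad S=(2\pi)^{-2}|\widehat\nu|^2,\qquad
  U_R(\mu)=\int\psi(\xi)^2e^{6i\arg\xi}\,S(\xi)\,d\xi.
\]
We have $U_R(\mu)=\iint\kappa(x-x')\,d\nu(x)\,d\nu(x')$ for a fixed Schwartz
function $\kappa$. So $U_R$ is vaguely continuous on every uniformly translation
bounded set of measures. Rotating $\mu$ by the angle $\alpha$ multiplies
$U_R(\mu)$ by $e^{6i\alpha}$.

\begin{theorem}[Single orientation]\label{single}
Let $\mu_n\in\cM(\rho_0)$ and $R_n\to\infty$. Then
\[
  R_n^{-2}\,|U_{R_n}(\mu_n)|\to6.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item \textbf{The linear programming bound:} The proof of Claim 1 below, applied to
  $\mu\in\cM(\rho)$, gives $(\rho_0/\rho)R^2\leq R^2+O(R)$. So $\cM(\rho)$ is
  empty for $\rho<\rho_0$. This is the Cohn--Elkies argument. The class
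  $\cM(\rho_0)$ contains $\rho_0^{-1}\sum_{x\in L}\delta_x$.
\item \textbf{The use of Theorem \ref{CE}:} We need only the properties of $F$
  stated there. In particular, nothing is assumed about the zero sets of $F$ and
  $\varphi$.
\end{enumerate}
\end{remark}

\begin{remark}[Outline of the proof of Theorem \ref{single}]
\begin{enumerate}
\item Localized to a disc of radius $R$, the linear programming inequality has
  slack $O(R)$. This forces $S$ to put mass about $6R^2$ within distance of order
  $1/R$ from the unit circle (Claims 1 and 2).
\item Positivity of $\mu$ allows mass at most about $R^2$ on each arc of length
  $\pi/3$. So equality holds for almost every such arc. This yields relations
  which hold on the support of $\mu$ (Claims 3 and 4).
\item The relations imply that, near almost every point, the mass sits at the
  vertices of a regular hexagon (Claim 5).
\item By the first step, the mass is nearly invariant under transport along
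  straight lines. This makes the hexagon independent of the point (Claim 6).
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{single}]
It suffices to prove that every subsequence has a further subsequence with the
stated limit, so we pass to subsequences freely. We drop the index $n$ from $R$,
$\nu$, $S$ and $\mu=\sum_iw_i\delta_{x_i}$. Constants do not depend on $n$.

By \eqref{gap} we have $\widehat\nu(\xi)=\widehat{\chi_R}(\xi)$ for
$|\xi|\leq1-1/R$. Hence
\begin{equation}\label{inside}
  \int_{|\xi|<1/R}S=R^2,\qquad S(\xi)=0\quad\text{for }1/R\leq|\xi|\leq1-1/R.
\end{equation}
Let $k$ be a Schwartz function with $\widehat k=1$ on $\DD$. Plancherel's theorem
and Lemma \ref{basic}(1) give, for every $\xi_0$,
\begin{equation}\label{balls}
  \int_{\xi_0+\DD}S\leq\int(|k|*\nu)^2dx\leq CR^2.
\end{equation}
We will also use Parseval's identity
\begin{equation}\label{parseval}
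  \iint\varphi\Big(\frac{x-x'}{s}\Big)d\nu(x)\,d\nu(x')
  =s^2\int F(s\xi)S(\xi)\,d\xi,\qquad s>0.
\end{equation}

\medskip
\noindent\textbf{Claim 1.} Let $P=\iint_{x\neq x'}\varphi(x-x')\,d\nu\,d\nu$. Then
\[
  P+\int_{|\xi|>1}|F|S\leq CR\qquad\text{and}\qquad
  \int_\cA\big||\xi|-1\big|\,S\leq CR.
\]

\noindent\textit{Proof of Claim 1.}
Take $s=1$ in \eqref{parseval}. Since $w_i\geq1/\rho_0$, the diagonal contributes
\[
  \rho_0\sum_iw_i^2\chi_R(x_i)^2\geq\int\chi_R^2\,d\mu=R^2
\]
to the left side, where the equality is \eqref{gap}. On the right side, the disc
$|\xi|<1/R$ contributes $R^2+O(1)$ by \eqref{inside}. On the ring
$1-1/R<|\xi|<1$ we have $F=O(1/R)$, so by \eqref{balls} this ring contributes
$O(R)$. As $F\leq0$ outside $\DD$, the first inequality follows. The second
follows from the first together with \eqref{delta}, \eqref{inside} and
\eqref{balls}. \hfill$\blacksquare$

\medskip
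\noindent\textbf{Claim 2.} $\int_\cA S=(6+o(1))R^2$.

\medskip
\noindent\textit{Proof of Claim 2.}
Differentiate \eqref{parseval} at $s=1$. With $r=|x-x'|$ on the left and $r=|\xi|$
on the right, we get
\begin{equation}\label{derivative}
  -\iint_{x\neq x'}r\varphi'(r)\,d\nu\,d\nu=\int\big(2F(r)+rF'(r)\big)S\,d\xi.
\end{equation}
The function $\varphi'$ vanishes at all zeros of $\varphi$, and $F'$ vanishes at
all zeros of $F$ in $[1+\delta,\infty)$. By compactness and rapid decay, for each
$\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{align*}
  |r\varphi'(r)|&\leq C_\varepsilon\varphi(r)+\varepsilon(1+r)^{-3}
     &&\text{for }r\geq0,\\
  |2F(r)+rF'(r)|&\leq C_\varepsilon|F(r)|+\varepsilon(1+r)^{-3}
     &&\text{for }r\geq1+\delta.
\end{align*}
By Claim 1, Lemma \ref{basic}(1) and \eqref{balls}, the left side of
\eqref{derivative} and the part $|\xi|\geq1+\delta$ of its right side are
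$O(C_\varepsilon R+\varepsilon R^2)$. So both are $o(R^2)$. The part
$|\xi|\leq1-\delta$ is $2R^2+O(1)$ by \eqref{inside}. On $\cA$ we have
$2F+rF'=-\frac13+O(|r-1|)$ by Lemma \ref{slope}. Using Claim 1 again, we obtain
$2R^2-\frac13\int_\cA S=o(R^2)$. \hfill$\blacksquare$

\medskip
By a \textbf{symbol} we now mean a function $a\in C_c^\infty(\cA)$, and we put
$G_a=a(D)\nu$. This is a Schwartz function with spectrum in $\supp a$. By Lemma
\ref{basic}(1),
\begin{equation}\label{decay}
  |G_a(x)|\leq C_a(1+|x|/R)^{-3}.
\end{equation}
We use the normalized norms
\[
  \|f\|^2=R^{-2}\int|f|^2dx,\qquad\|f\|_\mu^2=R^{-2}\int|f|^2d\mu.
\]
Note that $\|G_a\|^2=R^{-2}\int|a|^2S$. By Claim 1 this tends to $0$ whenever $a$
vanishes on the unit circle.

Let $m$ be a semiclassical measure of $g_n(y)=G_\psi(Ry)$ with $h=1/R$. By the
last observation and \eqref{decay}, the measure $m$ is carried by
$\RR^2\times S^1$, and
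\begin{equation}\label{limit}
  R^{-2}\int\beta_R\,G_a\overline{G_{a'}}\,dx\to
  \int\beta(y)\,a(\omega)\overline{a'(\omega)}\,dm(y,\omega)
\end{equation}
for all symbols $a,a'$ and all bounded continuous $\beta$. By Claim 2 the total
mass of $m$ is $6$. Let $\overline m$ be the projection of $m$ to $S^1$. Call an
angle $\alpha$ \textbf{regular} if none of the angles $\alpha+j\pi/3$, $j\in\ZZ$,
is an atom of $\overline m$. All but countably many angles are regular. Write
$J_\alpha$ for the open arc $(\alpha,\alpha+\pi/3)$.

By Lemma \ref{basic}(2) and \eqref{limit}, the seminorm
\[
  \cN(z,a)=\limsup_n\|z\chi_R+G_a\|_\mu,\qquad z\in\CC,
\]
satisfies $\cN(0,a)\leq C\|a\|_{L^2(\overline m)}$. It therefore extends
continuously to $\CC\times L^2(\overline m)$.

\medskip
\noindent\textbf{Claim 3.} If $\alpha$ is regular, then
$\cN(-1,\one_{J_\alpha})=0$, and the projection of $m|_{\RR^2\times J_\alpha}$ to
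$\RR^2$ is $\chi(y)^2dy$.

\medskip
\noindent\textit{Proof of Claim 3.}
Let $0\leq a\leq1$ be a symbol whose support has diameter less than $1$. Let
$\beta$ be either the constant $1$ or a real Schwartz function with compact
spectrum. For large $R$ the functions $\beta_R^2\chi_R^2$ and $\beta_R^2|G_a|^2$
have spectrum in $\DD$, so \eqref{gap} applies to them. Let $a'$ be a symbol equal
to $1$ near $\supp a$. For large $R$ it equals $1$ on the spectrum of
$\beta_R^2G_a$, and so
\[
  \int\beta_R^2\chi_R\overline{G_a}\,d\mu
  =\int\beta_R^2\overline{G_a}\,d\nu
  =\int\beta_R^2\overline{G_a}\,G_{a'}\,dx.
\]
Expanding the square and using \eqref{limit}, we find
\begin{equation}\label{square}
  \lim_n\|\beta_R(\chi_R-G_a)\|_\mu^2
  =\int\beta^2\chi^2dy-\int\beta^2(2a-a^2)\,dm.
\end{equation}
Every compact subarc of $J_\alpha$ has diameter less than $1$. So there is a
sequence of such symbols $a$ whose restrictions to $S^1$ increase to
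$\one_{J_\alpha}$. With $\beta=1$ this gives
\[
  0\leq\cN(-1,\one_{J_\alpha})^2=1-\overline m(J_\alpha).
\]
If $\alpha$ is regular, the masses of the six arcs $J_{\alpha+j\pi/3}$ add up to
$6$. Thus each is $1$, which proves the first assertion.

For general $\beta$, the left side of \eqref{square} is at most
$\sup\beta^2\cdot\cN(-1,a)^2$. It therefore tends to $0$ along the same sequence of
symbols, and $\int\beta^2\chi^2dy=\int\beta^2\one_{J_\alpha}dm$. The functions
$\beta^2$ with $\beta$ Schwartz of compact spectrum span a dense subspace of
$C_0(\RR^2)$, so the second assertion follows. \hfill$\blacksquare$

\medskip
By Claim 3 we can disintegrate $m=\chi(y)^2dy\,m_y(d\omega)$. For each regular
$\alpha$ we then have $m_y(J_\alpha)=1$ for almost every $y$. We denote the
rotation of a vector or of a function through $\pi/3$ by the superscript $+$.

\medskip
\noindent\textbf{Claim 4.} For every symbol $a$ we have
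$\|G_a-G_{a^+}\|_\mu\to0$.

\medskip
\noindent\textit{Proof of Claim 4.}
Let $\alpha,\alpha'$ be regular with $\alpha<\alpha'<\alpha+\pi/3$, and let $c$ be
the indicator function of $(\alpha,\alpha')$. Then
$c-c^+=\one_{J_\alpha}-\one_{J_{\alpha'}}$ in $L^2(\overline m)$, so
$\cN(0,c-c^+)=0$ by Claim 3. By linearity the same holds for every step function
$c$ with regular break points. Such functions approximate $a|_{S^1}$ uniformly.
Hence $\cN(0,a-a^+)=0$. \hfill$\blacksquare$

\medskip
\noindent\textbf{Claim 5.} There is a Borel function
$\theta\colon\RR^2\to[0,\pi/3)$ such that, for almost every $y$,
\[
  m_y=\sum_{j=0}^5\delta_{\omega_j(y)},\qquad\text{where }
  \omega_j(y)=\theta(y)+j\pi/3.
\]

\noindent\textit{Proof of Claim 5.}
Let $\omega,\omega'$ be unit vectors which make an angle in $(0,\pi/3)$. Then
$v=\omega-\omega'$ satisfies $|v-v^+|=|v|\in(0,1)$. Choose real symbols $a,a'$
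supported in small discs around $\omega,\omega'$, with $a(\omega)=a'(\omega')=1$.
The spectrum of
\[
  G_a\,\overline{G_{a'}}\;\overline{G_{a^+}}\,G_{a'^+}
\]
lies in a small disc around $v-v^+$, and hence in $\DD\setminus\{0\}$. By
\eqref{gap} the integral of this function against $\mu$ is $0$. By Claim 4 and
\eqref{decay}, replacing $a^+,a'^+$ by $a,a'$ changes the integral by $o(R^2)$. The
resulting function $|G_a|^2|G_{a'}|^2$ has spectrum near $0$, so \eqref{gap}
applies again and gives
\begin{equation}\label{disjoint}
  \int I_nI_n'\,dy\to0,\qquad\text{where}\quad
  I_n(y)=|G_a(Ry)|^2,\quad I_n'(y)=|G_{a'}(Ry)|^2.
\end{equation}

We check the assumptions of Lemma \ref{product}. The decay is \eqref{decay}. By
\eqref{limit} the weak limits are $\chi^2\int a^2dm_y$ and $\chi^2\int a'^2dm_y$.
Let $B,B'$ be short closed arcs containing the directions of the points of
$\supp a,\supp a'$, with $B\cap\pm B'=\emptyset$. Let $\Gamma$ (resp.\ $\Gamma'$)
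be the cone of vectors perpendicular to some element of $B$ (resp.\ $B'$). These
cones meet only in $0$.

Let $G^K$ be the part of $G_a$ with frequencies in $||\xi|-1|\leq K/R$. Claim 1
gives $\|G_a-G^K\|^2\leq C/K$. So $I_n$ is at $L^1$--distance at most $CK^{-1/2}$
from $|G^K(R\,\cdot)|^2$. Every point of the spectrum of the latter function is
within $2K$ of a vector $R(\omega_1-\omega_2)$ with $\omega_1,\omega_2\in B$. This
vector is perpendicular to $\omega_1+\omega_2$, so it lies in $\Gamma$. The same
argument applies to $I_n'$. Lemma \ref{product} and \eqref{disjoint} now yield
\[
  \int a^2dm_y\cdot\int a'^2dm_y=0\qquad\text{for almost every }y.
\]

Countably many sets $\{a\neq0\}\times\{a'\neq0\}$ cover all pairs
$(\omega,\omega')$ as above. Hence, for almost every $y$, distinct points of
$\supp m_y$ are at least $\pi/3$ apart. Also, for almost every $y$ we have
$m_y(J_\alpha)=1$ for all $\alpha$ in a countable dense set. So no gap in
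$\supp m_y$ is longer than $\pi/3$. The support is thus a regular hexagon, and
each vertex has mass $1$. \hfill$\blacksquare$

\medskip
\noindent\textbf{Claim 6.} The function $\theta$ is almost everywhere constant.

\medskip
\noindent\textit{Proof of Claim 6.}
Let $\sigma_n$ be the image of the measure $R^{-2}\psi^2S\,d\xi$ under the map
$\xi\mapsto\tau=R(|\xi|-1)$. By Claims 1 and 2,
$\int(1+|\tau|)\,d\sigma_n\leq C$. So we may assume that $\sigma_n$ converges
weakly to a measure $\sigma$ with $\int|\tau|\,d\sigma<\infty$. In the notation of
Lemma \ref{transport},
\[
  d(s)=\int|e^{is\tau}-1|^2d\sigma(\tau)\leq\int\min(4,s^2\tau^2)\,d\sigma(\tau).
\]
For $s>0$ we have $\min(4,s^2\tau^2)\leq2s|\tau|$. Dominated convergence shows
that $d(s)=o(s)$ as $s\downarrow0$.

Let $Z\subset\RR^2$ be a Borel set of measure zero. By Claim 5, the set of pairs
$(y,\omega)$ with $y\in Z$ or $\omega\notin\{\omega_0(y),\ldots,\omega_5(y)\}$ is
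$m$--null. Say that $y$ is $(j,s,Z)$--\textbf{bad} if the point
$y'=y+s\omega_j(y)$ lies in $Z$ or satisfies $\theta(y')\neq\theta(y)$. By Lemma
\ref{transport},
\begin{equation}\label{bad}
  \int_{\{y\text{ is }(j,s,Z)\text{--bad}\}}\chi^2dy\leq d(s)=o(s).
\end{equation}

We first find a level set of $\theta$ of positive area. Let $Z_j(Z)$ be the Borel
set of all $y$ which are $(j,s,Z)$--bad for almost every $s>0$. Averaging
\eqref{bad} over $s\in(0,s_0)$ and letting $s_0\to0$ shows that $Z_j(Z)$ has
measure zero. Put $Z=Z_1(\emptyset)$, pick $y\notin Z_0(Z)$, and let
$A=\{\theta=\theta(y)\}$. The line through $y$ in the direction $\omega_0(y)$ meets
$A\setminus Z$ in a set of positive length. Through each point of this set, the
line in the direction $\omega_1(y)$ meets $A$ in a set of positive length. By
Fubini's theorem $A$ has positive area.

On $A$ the six directions $\omega_j$ are constant, and they come in opposite pairs.
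Since $\chi>0$, the estimate \eqref{bad} implies that
\[
  \int_W|\one_A(z+s\omega_j)-\one_A(z)|\,dz=o(s)
\]
for every bounded open set $W$. So the distributional derivatives of $\one_A$ in
the directions $\omega_0$ and $\omega_1$ vanish. Thus $A$ has full measure.
\hfill$\blacksquare$

\medskip
By \eqref{limit} and Claims 5 and 6,
\[
  R^{-2}U_R(\mu)\to\int e^{6i\omega}\,dm=6e^{6i\theta}\int\chi^2dy=6e^{6i\theta}.
\]
This proves the theorem.
\end{proof}

\begin{corollary}\label{nonvanishing}
There are $R\geq2$ and $\rho_1>\rho_0$ such that $|U_R(\mu)|\geq4R^2$ for every
$\mu\in\cM(\rho_1)$.
\end{corollary}

\begin{proof}
By Theorem \ref{single} there is $R$ such that $|U_R|\geq5R^2$ on $\cM(\rho_0)$.
Suppose that for each $n$ some $\mu_n\in\cM(\rho_0+1/n)$ satisfies
$|U_R(\mu_n)|<4R^2$. By Lemma \ref{basic}(3) a subsequence converges to an element
of $\cM(\rho_0)$. This contradicts the continuity of $U_R$.
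\end{proof}

\section{Cubature formulas and designs on closed surfaces}\label{surfaces}

Here we transfer Corollary \ref{nonvanishing} to surfaces. A cubature formula with
large weights gives a nonzero value of $U_R$ in every tangent plane, and these
values form a continuous field of hexagons.

\begin{theorem}\label{main}
Let $\rho_1>\sqrt3/(8\pi^2)$ be the absolute constant from Corollary
\ref{nonvanishing}. Let $M$ be a closed connected Riemannian surface with nonzero
Euler characteristic. Then for all sufficiently large $t$ the following hold:
\begin{enumerate}
\item Every positive cubature formula of bandwidth $t$ on $M$ has a weight smaller
  than $1/(\rho_1t^2)$.
\item Every $t$--design on $M$ has more than $\rho_1|M|t^2$ points.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (2) is a special case of (1). Suppose that (1) fails. Then for a sequence
$t\to\infty$ there are formulas \eqref{cubature} in which all the numbers
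$w_i=t^2c_i$ are at least $1/\rho_1$. Let $k$ be a real radial Schwartz function
with spectrum in $\DD$. Applying \eqref{cubature} to $K_t(p,\cdot)$ and using
\eqref{kernel}, we get for every $p\in M$
\begin{equation}\label{local}
  \Big|\sum_iw_ik(t\dist(p,p_i))-\widehat k(0)\Big|
  \leq\frac Ct\sum_iw_i(1+t\dist(p,p_i))^{-3}.
\end{equation}

\medskip
\noindent\textbf{Claim 1.} The numbers
$H_t=\sup_p\sum_{\dist(p,p_i)\leq1/t}w_i$ are bounded as $t\to\infty$.

\medskip
\noindent\textit{Proof of Claim 1.}
For $r\geq1$, a ball of radius $r/t$ in $M$ is covered by $Cr^2$ balls of radius
$1/t$. Summing over dyadic shells, we see that the right side of \eqref{local} is
at most $CH_t/t$. Taking $k=k_0$ gives $H_t\leq\widehat{k_0}(0)+CH_t/t$, which
proves the claim. \hfill$\blacksquare$

\medskip
Let $\gamma\colon[0,\infty)\to[0,1]$ be continuous, equal to $1$ near $0$, and zero
beyond half the injectivity radius of $M$. An orthonormal frame at $p$ is a linear
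isometry $e\colon\RR^2\to T_pM$. For such a frame put
\[
  \mu_{t,e}=\sum_i\gamma(\dist(p,p_i))\,w_i\,\delta_{x_i},\qquad
  x_i=t\,e^{-1}\exp_p^{-1}(p_i),
\]
where terms with $\gamma=0$ are omitted. By Claim 1 these measures are uniformly
translation bounded. For fixed $t$ they depend continuously on $e$.

\medskip
\noindent\textbf{Claim 2.} Every vague limit $\mu$ of measures $\mu_{t,e}$, with
$t\to\infty$ and arbitrary frames $e$, belongs to $\cM(\rho_1)$.

\medskip
\noindent\textit{Proof of Claim 2.}
For large $t$, a fixed disc contains a bounded number of atoms of $\mu_{t,e}$, each
of mass at least $1/\rho_1$. So the same holds for $\mu$. It remains to prove
\eqref{gap}.

Fix $x\in\RR^2$ and apply \eqref{local} at the point $p'=\exp_p(ex/t)$. By Claim 1
the right side tends to $0$, and the points with $t\dist(p,p_i)>r$ contribute
$O(1/r)$ to the sum on the left. For fixed $r$, the remaining points satisfy
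$t\dist(p',p_i)=|x-x_i|+o(1)$. Hence $(k*\mu)(x)=\widehat k(0)$ for all $x$. Given a
Schwartz function $f$ with spectrum in $\DD$, choose $k$ so that $\widehat k=1$ at
$0$ and on the spectrum of $f$. Then
\[
  \int f\,d\mu=\int(f*k)\,d\mu=\int f\cdot(k*\mu)\,dx=\int f\,dx,
\]
as required. \hfill$\blacksquare$

\medskip
Let $R$ be as in Corollary \ref{nonvanishing}. By Claim 2, vague compactness and
the continuity of $U_R$, for large $t$ in our sequence we have
$U_R(\mu_{t,e})\neq0$ for \textit{every} frame $e$. Fix such a $t$. Let
$\widetilde M$ be $M$ with an orientation if $M$ is orientable, and its oriented
double cover otherwise. The function $e\mapsto U_R(\mu_{t,e})$ is continuous and
nowhere zero on the bundle of positive orthonormal frames of $\widetilde M$.
Rotating the frame by $\alpha$ multiplies it by $e^{-6i\alpha}$. It is therefore a
nowhere vanishing section of the sixth tensor power of the complex line bundle
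$T\widetilde M$. The Euler number of this bundle is six times the Euler
characteristic of $\widetilde M$, which is not zero. This is a contradiction.
\end{proof}

Since $|S^2|=4\pi$ and $4\pi\rho_0=\sqrt3/(2\pi)$, Theorem \ref{main} has the
following consequence, with $\eta=4\pi(\rho_1-\rho_0)$.

\begin{corollary}\label{sphere}
There is $\eta>0$ such that
\[
  N(t)\geq\Big(\frac{\sqrt3}{2\pi}+\eta\Big)t^2
\]
for all sufficiently large $t$.
\end{corollary}

The next example shows that the assumption on the Euler characteristic cannot be
dropped from Theorem \ref{main}.

\begin{example}
Let $M=\RR^2/L$, so that $|M|=1/\rho_0$. Its eigenfunctions are
$e^{i\lambda\cdot x}$ with $\lambda\in\Lambda$. The $n^2$ points of $(\frac1nL)/L$
average such a function exactly unless $\lambda\in n\Lambda\setminus\{0\}$, in which
case $|\lambda|\geq n$. So they form a $t$--design for $t=n-\frac12$, and their
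number is $(\rho_0+o(1))|M|t^2$.
\end{example}

\begin{remark}
Corollary \ref{nonvanishing} gives no estimate of $\rho_1$. Theorem \ref{main}
holds with any $\rho_1$ for which some continuous function with the rotation
behaviour of $U_R$ has no zero on $\cM(\rho_1)$, the function being defined on all
uniformly translation bounded sets of measures. The class $\cM(1/(4\pi^2))$ contains
the square lattice $2\pi\ZZ^2$ with equal weights, on which every such function
vanishes by symmetry. So this argument cannot give a constant larger than $1/\pi$
in Corollary \ref{sphere}. We do not know whether it reaches $1/\pi$.
\end{remark}

\begin{thebibliography}{BRV13}

\bibitem[BRV13]{BRV13}
A. Bondarenko, D. Radchenko, M. Viazovska,
\textit{Optimal asymptotic bounds for spherical designs},
Ann. of Math. 178 (2013), 443--452.

\bibitem[Bre02]{Bre02}
H. Brezis,
\textit{How to recognize constant functions. Connections with Sobolev spaces},
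Russian Math. Surveys 57 (2002), 693--708.

\bibitem[CE03]{CE03}
H. Cohn, N. Elkies,
\textit{New upper bounds on sphere packings I},
Ann. of Math. 157 (2003), 689--714.

\bibitem[DGS77]{DGS77}
P. Delsarte, J.M. Goethals, J.J. Seidel,
\textit{Spherical codes and designs},
Geom. Dedicata 6 (1977), 363--388.

\bibitem[G\'er91]{Ger91}
P. G\'erard,
\textit{Microlocal defect measures},
Comm. Partial Differential Equations 16 (1991), 1761--1794.

\bibitem[GL18]{GL18}
S. Ghosh, J.L. Lebowitz,
\textit{Generalized stealthy hyperuniform processes: maximal rigidity and the
bounded holes conjecture},
Comm. Math. Phys. 363 (2018), 97--110.

\bibitem[Gra14]{Gra14}
L. Grafakos,
\textit{Classical Fourier Analysis}, third edition, Springer, 2014.

\bibitem[HS96]{HS96}
R.H. Hardin, N.J.A. Sloane,
\textit{McLaren's improved snub cube and other new spherical designs in three
dimensions},
Discrete Comput. Geom. 15 (1996), 429--441.

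\bibitem[NH79]{NH79}
D.R. Nelson, B.I. Halperin,
\textit{Dislocation-mediated melting in two dimensions},
Phys. Rev. B 19 (1979), 2457--2484.

\bibitem[OAI26]{OAI26}
OpenAI,
\textit{A sharp Fourier certificate for planar circle packing},
preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Tar90]{Tar90}
L. Tartar,
\textit{$H$-measures, a new approach for studying homogenisation, oscillations and
concentration effects in partial differential equations},
Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 193--230.

\bibitem[TZS15]{TZS15}
S. Torquato, G. Zhang, F.H. Stillinger,
\textit{Ensemble theory for stealthy hyperuniform disordered ground states},
Phys. Rev. X 5 (2015), 021020.

\bibitem[XX26]{XX26}
Zhiqiang Xu, Zili Xu,
\textit{Spherical $t$-designs on $\mathbb S^2$ for every
$N\geq(\frac{4}{\pi\sqrt3}+o(1))t^2$},
arXiv:2612.32057.

\bibitem[Yud97]{Yud97}
V.A. Yudin,
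\textit{Lower bounds for spherical designs},
Izv. Math. 61 (1997), 673--683.

\bibitem[Zwo12]{Zwo12}
M. Zworski,
\textit{Semiclassical Analysis}, Graduate Studies in Mathematics 138,
American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
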